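\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[KdV with Large Quasi-Periodic Initial Data]{ON THE LONG-TIME BEHAVIOR OF SOLUTIONS OF THE KDV EQUATION WITH LARGE QUASI-PERIODIC INITIAL DATA}
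\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the KdV equation with analytic quasi-periodic initial data of arbitrary size and a Diophantine frequency vector. The solution is global and analytic, it is bounded uniformly in time with all its spatial derivatives, and the gradient of its primitive on the torus grows at most linearly. If the Lyapunov exponent of the initial Schr\"odinger operator is positive at one point of the spectrum, we prove that the linear rate is attained and that a fixed amount of $L^2$ mass escapes to arbitrarily high Fourier modes. The solution is then not almost periodic in time. In particular, Deift's conjecture fails for $\lambda(\cos x+\cos\alpha x)$ with Diophantine $\alpha$ and large $\lambda$, and the uniform estimate of Damanik and Goldstein is false without a smallness assumption.
\end{abstract}

\maketitle

\section{The Main Results}

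The Korteweg--de Vries equation
\begin{equation}\label{kdv}
u_t+u_{xxx}-6uu_x=0
\end{equation}
began as a model for shallow water waves and became the prototype of an integrable PDE. (Multiplying $u$ by $-6$ gives the normalization of \cite{DG}.) Its flow deforms the operator $H=-\partial_x^2+u$ isospectrally \cite{Lax}. For periodic data, inverse spectral theory turns the flow into a translation on a torus, so that solutions are almost periodic in time \cite{MT}. Deift \cite{De} conjectured that the same conclusion holds for almost periodic data. We consider real quasi-periodic data
\begin{equation}\label{data}
u_0(x)=U_0(x\omega),\qquad U_0(\theta)=\sum_{n\in\Z^\nu}c(n)e^{in\theta},\qquad |c(n)|\le B_0e^{-\kappa_0|n|},
\end{equation}
and assume throughout that for some $a_0,b_0>0$,
\begin{equation}\label{dc}
|n\omega|\ge a_0|n|^{-b_0},\qquad n\in\Z^\nu\setminus\{0\}.
\end{equation}

Local solutions were constructed by Tsugawa \cite{Ts}. For small $B_0$, Damanik and Goldstein \cite{DG} obtained a global solution
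\begin{equation}\label{sol}
u(t,x)=U(t,x\omega),\qquad U(t,\theta)=\sum_{n\in\Z^\nu}c(t,n)e^{in\theta},
\end{equation}
whose coefficients decay exponentially, uniformly in $t$. Binder, Damanik, Goldstein and Luki\'c \cite{BDGL} proved that it is almost periodic in time. The conjecture also holds for other reflectionless classes \cite{Eg,EVY}, and for the Toda lattice with subcritical data \cite{LYZZ}. Kotani \cite{Ko2} constructed the flow for smooth ergodic data of any size. Wang \cite{Wa} recently proved global well-posedness for all data with bounded derivatives, with the estimate $|\partial_x^ku|\le C(1+|t|)^{k+2+\ve}$, and also in high Sobolev spaces on the torus.

In the negative direction, a program for a counterexample was proposed in \cite{DLVY}. Chapouto, Killip and Vi\c{s}an \cite{CKV} found rough almost periodic data whose evolution becomes discontinuous, and smooth limit-periodic counterexamples appear in \cite{Zh}. These works leave open the class \eqref{data}, including the example $\cos x+\cos\alpha x$ singled out in \cite{DG}. Our first result shows what survives of the theorem of Damanik and Goldstein for large data.

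\begin{thma}
Assume \eqref{data} and \eqref{dc}, with arbitrary $B_0,\kappa_0>0$.

$(1)$ Equation \eqref{kdv} has a unique global solution \eqref{sol} whose coefficients decay exponentially in $n$, locally uniformly in $t$.

$(2)$ Every derivative $\partial_x^ku$, $k\ge0$, is bounded on $\R^2$.

$(3)$ We have $\sup_\theta\big|\sum_{n\ne0}\frac{n}{n\omega}c(t,n)e^{in\theta}\big|\le C(1+|t|)$. In particular,
\[
\mathcal M(t):=\Big(\sum_{n\ne0}\frac{|n|^2}{(n\omega)^2}|c(t,n)|^2\Big)^{1/2}\le C(1+|t|).
\]
\end{thma}

Part (1) can also be deduced from \cite{Wa} by a standard persistence argument, and part (2) combines classical facts. Part (3) comes from an exact formula for the linearized flow.

Our main result shows that the linear bound is optimal and that uniform decay fails. Let $\Sigma$ be the spectrum of $-\partial_x^2+u_0$, and let $L$ be its Lyapunov exponent.

\begin{thmb}
Assume in addition that $L(E)>0$ for some $E\in\Sigma$. Then there is $c_0>0$ with the following properties.

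$(1)$ $\frac1T\int_0^T\mathcal M(t)\,dt\ge c_0T$ for all large $T$.

$(2)$ For every $n_0$,
\[
\limsup_{T\to\infty}\frac1T\int_0^T\sum_{|n|>n_0}|c(t,n)|^2\,dt\ge c_0.
\]

Consequently, $\{U(t):t\ge0\}$ is not precompact in $L^2(\T^\nu)$ and is unbounded in $H^s(\T^\nu)$ for every $s>0$. The map $t\mapsto u(t,\cdot)$ is not almost periodic in the uniform norm, nor even in the mean-square norm.
\end{thmb}

\begin{corollary}\label{cor}
If $(1,\alpha)$ obeys \eqref{dc} and $|\lambda|$ is large, the solution with initial data $\lambda(\cos x+\cos\alpha x)$ is not almost periodic in time. For every $\nu\ge2$ and every $\omega$ obeying \eqref{dc}, the same is true for a nonempty open set of analytic $U_0$.
\end{corollary}

\begin{remark}
We do not prove a converse when $L$ vanishes on $\Sigma$. Nor do we decide whether the scalar function $t\mapsto u(t,x)$ can be almost periodic for a fixed $x$.
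\end{remark}

The mechanism is the following. Where $L>0$, the solution behaves like a gas of solitons. Their energies, and hence their velocities, depend on the phase $\theta$. Two phases at distance $1/t$ therefore give visibly different configurations at time $t$. The difficulty is that the gas is dense. Solitons with nearly equal energies tunnel into each other, and this could conceal the effect.

In Section~\ref{s2} we first derive the formula for the linearized flow. It reduces Theorem~B to the non-decay of a single conserved density. We then compute space-time averages of conserved densities and of their products. Here we use the div-curl lemma \cite{Ta}, velocity averaging \cite{GLPS}, and a rigorous form of El's equation of state for a soliton gas \cite{El}. The section ends with estimates at time zero, obtained by semi-algebraic arguments in the spirit of \cite{Bo}. In Section~\ref{s3} we control the tunneling by counting collisions and prove the theorems.

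\section{Preliminary Lemmas}\label{s2}

Functions on $\T^\nu=(\R/2\pi\Z)^\nu$ are also read as functions of $x$ along the lines $\theta+x\omega$; thus $u(t,x)=U(t,\theta+x\omega)$ from now on. We write $\E$ for the mean over $\theta$, and $\partial=\partial_x$. The mean-zero primitive of $F-\E F$ is $\partial^{-1}F$. By \eqref{dc}, $\partial^{-1}$ preserves $C^\infty(\T^\nu)$, and orbit segments of length $C\ve^{-C}$ are $\ve$-dense. \textbf{A dot denotes the derivative in one fixed coordinate $\theta_i$.} Constants $c,C$ may depend on $U_0$ and $\omega$.

Let $G(z)=(H-z)^{-1}$, let $g(z)$ be the diagonal of its kernel, and let $N$ be the integrated density of states. We use the following known results.

\smallskip\noindent
(F1) \cite{JM,Ko1} $N$ is continuous and $dN$ has support $\Sigma$. For $z\notin\R$, the function $w(z)=\E\frac1{2g(z)}$ obeys $\Re w=L$ and $w'=-\E g=-\int\frac{dN(E)}{E-z}$. The function $L$ is subharmonic, with $\Delta L=2\pi\,dN$. For a.e.\ $\theta$, we have $\Re g(E+i0)=0$ a.e.\ on $\{L=0\}$.

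\smallskip\noindent
(F2) \cite{DS} For large $E$ there are two bounded Floquet solutions, so that $L(E)=0$, unless $\sqrt E$ lies in one of a family of intervals $I_n$, $n\in\Z^\nu$, with $|I_n|\le C\exp(-|n|^{1/2})$ and $\sup I_n\le C(1+|n|)$.

\smallskip\noindent
(F3) \cite{DK}; see also \cite{GS,BKV}. $L$ is jointly continuous in the energy and in the analytic function $U_0$. On a compact interval where $L>0$, it has modulus of continuity $C\exp(-c|\log\delta|^c)$.

\smallskip\noindent
(F4) The Yomdin--Gromov theorem, with the bounds of \cite{BN}. A $k$-dimensional subset of a fixed cube, defined by a bounded number of polynomial equations and inequalities of degree at most $D\ge2$, is the union of at most $D^C$ images of $(0,1)^k$ under maps with bounded $C^1$ norm.

\smallskip
Put $B=-4\partial^3+6u\partial+3u_x$. Let $W(t,s)$ be the propagator of $\phi_t=B\phi$, and $W=W(t,0)$. It is real and unitary, it preserves the Sobolev and Schwartz spaces, and $H(t)=WH(0)W^*$. Hence $N$, $w$ and $L$ do not depend on $t$.

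\begin{lemma}\label{global}
Parts $(1)$ and $(2)$ of Theorem~A hold.
\end{lemma}

\begin{proof}
The operator $\partial^3$ is skew on $H^s(\T^\nu)$. For a fixed integer $s>\nu/2+1$, the energy method therefore gives a unique local solution. It is smooth, and it continues as long as its $H^s$ norm stays bounded.

We use trace formulas as in \cite{Cr,GeS}. Let $E_0=\min\Sigma$ and $Z=\{E>E_0:L(E)>0\}$. By (F1), the exponential representation of the Herglotz function $g$ reads, for a.e.\ $\theta$,
\[
\log\big(2\sqrt{E_0-z}\,g(z)\big)=\int_Z\frac{\xi(E)-\frac12}{E-z}\,dE,\qquad 0\le\xi\le1.
\]
By (F2), Lebesgue measure on $Z$ has finite moments of all orders. Expand both sides as $z\to-\infty$. On the left, the coefficient of $z^{-k}$ is a nonzero multiple of $\partial^{2k-2}u$ plus a polynomial in $E_0,u,\dots,\partial^{2k-4}u$. Induction and interpolation bound all $\partial^ku$ independently of $t$.

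On each line, $\partial_\theta^\alpha u$ solves $y_t+y_{xxx}-6(uy)_x=F_\alpha$, where $F_\alpha$ involves only lower $\theta$-derivatives. The propagator of this equation is bounded on every Sobolev space on $\R$, and commuting it twice with $x$ costs four derivatives. Summing over a partition of unity shows that it is bounded on $C_b^\infty(\R)$. By induction, all $\partial_\theta^\alpha U$ are bounded on bounded time intervals, so the solution is global.

For analyticity, put $y_k=\sum_{|\alpha|=k}\|\partial_\theta^\alpha U\|_{H^s}/\alpha!$. The energy estimate gives
\[
\partial_ty_k\le Cy_0y_k+C\sum_{l=1}^k(k-l+1)\,y_l\,y_{k-l+1}.
\]
So $Y=\sum_{k=2}^my_k\sigma^k$ obeys $Y_t\le C_T(Y+(\sigma+Y)Y_\sigma)$ on $[0,T]$, uniformly in $m$. Along $\sigma=\sigma_0e^{-2C_Tt}$ we get $Y\le C\sigma_0^2e^{C_Tt}$ as long as $Y\le\sigma$. For small $\sigma_0$ this holds on all of $[0,T]$. Negative times are symmetric.
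\end{proof}

We next set up the conservation laws. A family of operators $A_\theta$ on $L^2(\R)$ is \emph{covariant} if translation by $x$ conjugates $A_\theta$ to $A_{\theta+x\omega}$. Such families carry the trace
\[
\tau(A)=R^{-1}\,\E\operatorname{tr}(1_{[0,R]}A1_{[0,R]}),\qquad \|A\|_2^2=\tau(A^*A),
\]
which does not depend on $R$. The same formula defines a trace on families that are covariant only under $x\in R\Z$. Fix a constant $\lambda_0$ with $\Lambda=H+\lambda_0\ge1$, and write $A_1\circ A_2=\frac12(A_1A_2+A_2A_1)$.

A real symmetric covariant $A$, given at time zero, is \emph{regular} if $\Lambda^2A\Lambda^2$ is bounded. We put $A(t)=WAW^*$, let $\rho_A(t,x)$ be the diagonal of its kernel, and abbreviate $\rho_f=\rho_{f(H)}$. The equation $\partial_tA(t)=[B,A(t)]$ gives
\begin{equation}\label{cons}
\partial_t\rho_A+\partial j_A=0,\qquad j_A=-2\partial^2\rho_A+6u\rho_A-12\rho_{H\circ A}.
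\end{equation}
The vectors $\Lambda^{-1}\delta_x$ and $\Lambda^{-1}\partial\delta_x$ are bounded in $L^2$. Hence $\rho_A$, $\partial\rho_A$ and $j_A$ are bounded uniformly in $t$, and
\begin{equation}\label{l2}
\E\rho_A(t)^2\le C\|\Lambda A\|_2^2.
\end{equation}
For two operators $A_1,A_2$, formula \eqref{cons} yields
\begin{equation}\label{jac}
\rho_1j_2-j_1\rho_2=12(\rho_{H\circ A_1}\rho_2-\rho_1\rho_{H\circ A_2})+2\partial(\rho_2\partial\rho_1-\rho_1\partial\rho_2).
\end{equation}
Both \eqref{cons} and \eqref{jac} also hold for rank one operators. In particular, if $h_x=\rho_A$ and $h_t=-j_A$, then
\begin{equation}\label{heis}
\tfrac d{dt}W^*hW=12\,W^*(\rho_{H\circ A}-H\circ\rho_A)W
\end{equation}
as quadratic forms. They hold as well with $\rho_A$ and $\rho_{H\circ A}$ replaced by $g(z)$ and $zg(z)$; we call the resulting current $j_g$.

The next lemma solves the linearized equation in terms of $W$. Put $p=\partial^{-1}\dot u$.

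\begin{lemma}\label{formula}
There are real covariant operators $K(t)=-K(t)^*$ and $V=V^*$ such that $V$ and $\dot V-[K(0),V]$ are regular and
\begin{equation}\label{KV}
\dot u=V(t)+[K,H],\qquad \dot W=K(t)W-WK(0).
\end{equation}
The kernel $S(t;x,y)=\sgn(x-y)K(t;x,y)$ is continuous, with diagonal $p/4$. The operator $\Lambda\circ S(0)$ is bounded, the density $v=\rho_V$ has a bounded primitive at $t=0$, and
\begin{equation}\label{duh}
W^*S(t)W=S(0)-12\int_0^tW(0,s)\,v(s)\,W(s,0)\,ds.
\end{equation}
\end{lemma}

\begin{proof}
Let $\gamma=1+O(z^{-1})$ be the formal expansion of $1/(2\sqrt{-z}\,g)$ in powers of $(z+\lambda_0)^{-1}$. Its coefficients are differential polynomials in $u$, and it obeys the classical identities
\[
u-z=-z\gamma^2+\gamma^{1/2}(\gamma^{-1/2})_{xx},\qquad \gamma_t=((4z+2u)\gamma)_x.
\]
Put $a=\gamma^{-1}\partial^{-1}\dot\gamma=\sum_{k\ge1}a_k(z+\lambda_0)^{-k}$. Differentiate the identities in $\theta_i$, using $\dot\gamma=(a\gamma)_x$ and the fact that $\theta_i$-derivatives have mean zero. This gives
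\[
\dot u=2(u-z)a_x+u_xa-\tfrac12a_{xxx},\qquad a_t=(4z+2u)a_x-2u_xa+2\dot u.
\]
In particular $a_1=-p/2$. The operators $D_a=a\partial-\frac12a_x$ obey
\[
[D_a,H]=2ua_x+u_xa-\tfrac12a_{xxx}-2a_xH,\qquad [D_a,D_b]=D_{ab_x-a_xb},
\]
and $B=4\partial H+D_{2u}$. It follows that $K^0=\sum_{k\le20}D_{a_k}\Lambda^{-k}$ solves
\[
[K^0,H]=\dot u,\qquad \partial_tK^0-[B,K^0]=\dot B
\]
up to errors of the form (first order operator)$\cdot\Lambda^{-20}$. So its antisymmetric part $K^1$ solves both equations up to errors that remain bounded after multiplication by $\Lambda^8$ on both sides. Define
\[
K(t)=K^1(t)+\int_0^tW(t,s)\big(\dot B-\partial_sK^1+[B,K^1]\big)W(s,t)\,ds.
\]
Then $\partial_tK-[B,K]=\dot B$ exactly, which gives the formula for $\dot W$. Moreover, $\dot u-[K,H]$ commutes with $\partial_t-B$. Hence it equals $WVW^*$, where $V$ is its value at $t=0$. This $V$ is one of the errors above and has the stated regularity.

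The kernel of $K^1$ decays exponentially and is smooth on each of the closed half-planes $x\ge y$ and $x\le y$. The kernel of $K-K^1$ is $C^4$. In the variables $X=(x+y)/2$ and $r=x-y$, antisymmetry gives
\[
K=k_0(X)\sgn r+k_1(X)r+O(r^2),\qquad S=k_0+k_1|r|+O(r^2),
\]
with $k_0=-a_1/2=p/4$. For $r\ne0$, the kernel of $V(t)$ is $(-2\partial_X\partial_r+u(x)-u(y))K$. Letting $r\to0$ gives $v=-2\partial k_1$.

On kernels, $\partial_t-[B,\cdot]$ acts as $12\partial_X\partial_r^2$ plus terms of order at most one in $\partial_r$. It annihilates $K$, and hence $S$, for $r\ne0$. Therefore
\[
\partial_tS-[B,S]=24(\partial k_1)\delta(r)=-12v\,\delta(r).
\]
Testing against Schwartz solutions of $\phi_t=B\phi$ gives \eqref{duh}.
\end{proof}

\begin{lemma}\label{linear}
We have
\begin{equation}\label{Sbd}
|S(t;x,y)|+\|S(t;x,\cdot)\|_{L^2}+\tau(|S(t)|)+|\dot v(t,x)|\le C(1+|t|),
\end{equation}
and
\begin{equation}\label{energy}
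\tfrac d{dt}\tau(S(t)V(t))=-12\,\E v^2,\qquad \tfrac d{dt}\|S(t)\|_2^2=-6\,\E[vp].
\end{equation}
\end{lemma}

\begin{proof}
Choose $h$ with $h_x=v$, $h_t=-j_V$ and $h(0)$ bounded. Then $|h|\le C(1+|t|)$. By \eqref{duh} and \eqref{heis}, $\|\Lambda\circ S(t)\|\le C(1+|t|)$. Now
\[
S=2\int_0^\infty e^{-s\Lambda}(\Lambda\circ S)e^{-s\Lambda}ds,\qquad 2\int_0^\infty\|e^{-s\Lambda}\delta_x\|^2ds=\Lambda^{-1}(x,x)\le C.
\]
This bounds the first three terms in \eqref{Sbd}. By \eqref{KV}, $\dot v$ is the diagonal of $[K,V(t)]$ plus the density of a regular operator. Since $|K(x,y)|=|S(x,y)|$, the Cauchy--Schwarz inequality bounds the fourth term. To obtain \eqref{energy}, pair the derivative of \eqref{duh} with $V$ and with $2W^*SW$.
\end{proof}

\begin{lemma}\label{equi}
Let $f$ be supported in a fixed compact set, with $|f^{(k)}|\le C_k\delta^{-k}$ and $0<\delta\le1$. Then
\[
|\partial^{-1}\rho_f|\le C\delta^{-C}(1+|t|)^{1-c},\qquad |\partial^{-1}u|\le C(1+|t|)^{1-c}.
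\]
\end{lemma}

\begin{proof}
Put $e=\partial^{-1}\rho_f$. The Helffer--Sj\"ostrand formula and the Combes--Thomas estimate give $|f(H)(x,y)|\le C\delta^{-C}(1+|x-y|)^{-3}$. They also bound each $C^k(\T^\nu)$ norm of $\rho_f(0)$, and hence of $e(0)$, by a power of $1/\delta$.

By \eqref{KV}, $\dot\rho_f$ is the diagonal of $[K,f(H)]$ plus $\rho_A$, where $A$ is the derivative of $f(H(0))$ in the direction $V$. This $A$ is regular, with norm at most $C\delta^{-C}$. The diagonal of the commutator is the $x$-derivative of
\[
2\iint_{y_1<x<y_2}K(y_1,y_2)\,f(H)(y_1,y_2)\,dy_1dy_2,
\]
and $\rho_A(t)-\rho_A(0)=-\partial\int_0^tj_A$. Thus $|\nabla_\theta e|\le C\delta^{-C}(1+|t|)$. Also $|e_x|\le C$. Moving along an $\ve$-dense orbit segment bounds the oscillation of $e$ by $C\ve^{-C}+C\delta^{-C}(1+|t|)\ve$. Take $\ve$ to be a small negative power of $1+|t|$. The proof for $u$ is the same, because $|p|\le C(1+|t|)$.
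\end{proof}

At time zero, put $\Pi_sA=\frac1{2s}\int_{-s}^se^{irH}Ae^{-irH}dr$. By the mean ergodic theorem, the limit
\[
Q=\lim_{s\to\infty}\Pi_sV
\]
exists in $\|\cdot\|_2$. It is regular and commutes with $H$. One should think of $Q$ as multiplying each eigenfunction by the $\theta_i$-derivative of its eigenvalue. For $f\in C_c^\infty$, \eqref{KV} gives
\begin{equation}\label{Q}
f(H)^2Q=\lim_{s\to\infty}\Pi_s\big(f(H)\dot uf(H)\big),\qquad \tau(Qf(H))=\tau(\dot uf(H))=0.
\end{equation}
The last equality holds because $N$ is invariant under translations of $U_0$. Define the bounded function $\varkappa\ge0$ by $\tau(Q^2f(H))=\int f\varkappa\,dN$.

\begin{lemma}\label{vQ}
$\frac1T\int_0^T\E(v-\rho_Q)^2dt\to0$ as $T\to\infty$.
\end{lemma}

\begin{proof}
Let $Z$ be real, antisymmetric, covariant, bounded, and supported in a bounded spectral subspace of $H$. The derivation of \eqref{duh} and of the first identity in \eqref{energy} applies with $K=WZW^*$ and $V=[H,Z]$. In this case $\|S(t)\|_2=\|Z\|_2$, so $\int_0^\infty\E\rho_{[H,Z]}^2dt<\infty$. Each $V-\Pi_sV$ is a commutator with $H$. Hence $V-Q$ is a limit of operators $[H,Z]$ in the norm $\|\Lambda\,\cdot\,\|_2$, and \eqref{l2} finishes the proof.
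\end{proof}

We turn to space-time averages. Fix a smooth, compactly supported probability density on the $(t,x)$-plane, and let $\av F_r$ be the convolution of $F$ with its dilate to scale $r$. Put
\[
\|F\|_T^2=\frac2T\int_0^\infty e^{-2t/T}\,\E|F|^2\,dt.
\]

\begin{defi}
Let $\ell=\ell(T)\to\infty$ with $\ell=o(T)$. We write $F_1\simeq F_2$ if $\|\av{F_1-F_2}_{\ve\ell}\|_T\to0$ as $T\to\infty$, for every $\ve>0$. The scale $\ell$ is \emph{admissible} if $u\simeq\E u$ and $\rho_f\simeq\int f\,dN$ for all $f\in C_c^\infty$.
\end{defi}

By Lemma~\ref{equi}, the scale $\ell=T/\log T$ is admissible. In the next four lemmas $\ell$ is any admissible scale. By \eqref{l2}, the relation for $\rho_f$ extends to bounded Borel functions with compact support. Also $g\simeq-w'$, because $\rho_{1_{(-\infty,E]}}\le C(1+|E|)^{1/2}$. Note that if $F\simeq0$ is bounded, then $\frac1T\int_0^T\E F\,dt\to0$.

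\begin{lemma}\label{divcurl}
Let $(\rho_1,j_1)$ and $(\rho_2,j_2)$ be bounded solutions of $\rho_t+j_x=0$. If $\rho_1\simeq\bar\rho$ and $j_1\simeq\bar\jmath$ with constants $\bar\rho,\bar\jmath$, then $\rho_1j_2-j_1\rho_2\simeq\bar\rho j_2-\bar\jmath\rho_2$.
\end{lemma}

\begin{proof}
Let $h_x=\rho_1-\bar\rho$, $h_t=\bar\jmath-j_1$ and $e=h-\av h_{\ve_1\ell}$, so that $|e|\le C\ve_1\ell$. The difference of the two sides is $(ej_2)_x+(e\rho_2)_t$ plus a term that tends to zero in $\|\cdot\|_T$. The average of these derivatives at scale $\ve\ell$ is $O(\ve_1/\ve)$. Let $\ve_1\to0$.
\end{proof}

The next lemma produces the effective velocity $\beta(E)$ and the equation of state.

\begin{lemma}\label{state}
There are an analytic function $m$ on $\C\setminus\R$ and a locally bounded function $\beta$ on $\Sigma$ such that $j_g\simeq m'$, and $j_f\simeq\int f\beta\,dN$ for bounded Borel $f$ with compact support. The ratio $m'/w'$ is not constant. The function $M=\Re m$ extends continuously to $\C$, is even in $\Im z$, and obeys
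\begin{equation}\label{eos}
\Delta M=-\beta\,\Delta L,\qquad M+\beta L=0\quad dN\text{-a.e.}
\end{equation}
\end{lemma}

\begin{proof}
For $z\notin\R$, the system $H\psi=z\psi$, $\psi_t=(4z+2u)\psi_x-u_x\psi$ has the solutions $\psi_\pm=\sqrt g\,e^{\mp\Phi}$, where
\[
\Phi_x=\frac1{2g},\qquad \Phi_t=\frac{4z+2u}{2g}.
\]
For fixed $z$, the functions $g$, $1/g$, $g_x$ and their $z$-derivatives are bounded. Hence the Wronskian $\Xi=\psi_-\partial_z\partial\psi_+-\partial\psi_-\,\partial_z\psi_+$ equals $\partial_z\Phi+O(1)$. Differentiation gives $\Xi_x=-g$ and $\Xi_t=j_g$.

Call a sequence $(T_n,t_n,\theta_n)$ with $T_n\to\infty$ \emph{typical} if $u$ and all $\rho_f$ converge weakly to their means after the substitution $\theta=\theta_n$, $(t,x)=(t_n+\ell s,\ell y)$. Consider the probability measure that defines $\|\cdot\|_T$. By admissibility, there are events of probability tending to one from which every sequence is typical. To prove the relations $\simeq$, it thus suffices to show that all weak limit points of $u\rho_f$ along typical sequences are one and the same constant.

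Pass to a subsequence along which all $u\rho_f$ converge weakly and $\Phi/\ell$, normalized to vanish at $s=y=0$, converges locally uniformly. The $y$-derivative of the limit has the same $z$-derivative as $w$, and the same asymptotics $\sqrt{-z}+o(1)$ at $\pm i\infty$. So the limit is $w(z)y+\mu(z,s)$. Let $m$ be the difference quotient of $\mu$ over an interval $[s_1,s_2]$. Then $m'$ is the limit of the averages of $(6u-12z)g$ over any rectangle above $[s_1,s_2]$. Hence
\[
m'(z)=\int\frac{\beta_0(E)-12z}{E-z}\,dN(E),\qquad |\beta_0|\le6\sup|u|,
\]
where $\int f\beta_0\,dN$ is the limit of the averages of $6u\rho_f$. In particular $m'/w'\sim12z$ at $i\infty$. Put $\beta=\beta_0-12E$. The function $M$ is even in $\Im z$, and locally it is the logarithmic potential of $-\beta\,dN$ plus a harmonic function. So $\Delta M=-\beta\Delta L$. Locally, both functions $CL\pm M$ are subharmonic, and their sum is continuous by (F3). Therefore $M$ is continuous.

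Let $\mathcal T(z)$ be the transfer matrix of the linear system between the rescaled points $(s_1,\sigma s_1)$ and $(s_2,\sigma s_2)$. The functions $\ell^{-1}\log\|\mathcal T\|$ are subharmonic on $\C$ and locally uniformly bounded. Off $\R$ they converge to $(s_2-s_1)|M+\sigma L|$. Thus $|M+\sigma L|$ is subharmonic for every real $\sigma$. This says that
\[
\pm(\sigma-\beta)\ge0\quad dN\text{-a.e.\ on the open set }\{\pm(M+\sigma L)>0\}.
\]
Hence $\beta=-M/L$ a.e.\ on $\{L>0\}$. Also $M=0$ on $\{L=0\}\subset\Sigma$, since $\beta$ is locally bounded. This proves \eqref{eos}.

Finally, let $\tilde m$ be the difference of two functions obtained in this way, and $\tilde M=\Re\tilde m$. Where $\tilde M\ne0$, we have $L>0$ and $\Delta\tilde M=(\tilde M/L)\Delta L$. So $|\tilde M|$ is subharmonic. The averages of $u$ have the same limit in both cases. Hence $\tilde m'$ is a difference of averages of $6u(g-g_0)$, where $g_0=1/(2\sqrt{-z})$. With $\eta=|\Im z|$, the resolvent identity gives $|\tilde m'|\le C\eta^{-3/2}$ for $\eta\ge1$. The Schwarz--Pick lemma, applied to $g$, gives $|\tilde m'|\le C/\eta$ for $\eta\le1$. Therefore $|\tilde M|\le C+C\log_+(1/\eta)$. By the sub-mean value inequality $|\tilde M|$ is bounded on $\C$, and so it is constant. Thus $m'$, and with it $\beta_0$, is unique.
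\end{proof}

\begin{lemma}\label{aver}
Let $A$ be regular and commute with $H$. If $\tau(Af(H))=0$ for all $f\in C_c^\infty$, then $\rho_A\simeq0$ and $j_A\simeq0$.
\end{lemma}

\begin{proof}
By \eqref{cons} and \eqref{l2}, we may assume that $A$ is supported in a bounded spectral interval. Divide it into consecutive intervals $I_1,\dots,I_q$ of equal $dN$-measure, and let $\beta_k$ be the mean of $\beta$ on $I_k$.

Suppose that $P$ commutes with $H$ and $0\le P\le1_{I_k}(H)$. Apply \eqref{jac} and Lemma~\ref{divcurl} to $A_1=1_{I_l}(H)$ and $A_2=P$. We find that $j_P-\beta_l\rho_P$ is equivalent under $\simeq$ to a nonnegative function if $l>k$, and to a nonpositive function if $l<k$. In particular, $\beta$ is nonincreasing. Moreover, its level sets are $dN$-null. Otherwise $\beta=\sigma$ on an open interval of positive $dN$-measure. By \eqref{eos}, $M+\sigma L$ would be harmonic across this interval and vanish on it. Being even, it would vanish identically, and $m'/w'$ would be constant.

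Fix $\ve$, and put $A_k=A1_{I_k}(H)$ and
\[
y_k=\av{\rho_{A_k}}_{\ve\ell},\qquad r_k=\av{j_{A_k}-\beta_k\rho_{A_k}}_{\ve\ell}.
\]
Then $\|y_k\|_T+\|r_k\|_T\le C/q+o(1)$. The inequalities above, applied to the positive and negative parts of $A_k$, give $\|r_k\|_T\le C(\beta_{k-1}-\beta_{k+1})/q+o(1)$ for $1<k<q$. Hence $\sum_k\|r_k\|_T\le C/q+o(1)$.

We have $(\partial_t+\beta_k\partial)y_k=-\partial r_k$. Multiply by $e^{-t/T}1_{t>0}$ and take the Fourier transform in $(t,\theta)$, with dual variables $(\sigma,n)$ and $\xi=n\omega$:
\[
\big(T^{-1}+i(\sigma+\beta_k\xi)\big)\tilde y_k=\hat y_k(0,n)-i\xi\tilde r_k.
\]
The mode $n=0$ of $y_k$ vanishes by hypothesis. Given $\delta>0$ and $(\sigma,n)$, call $k$ resonant if $|\sigma+\beta_k\xi|<\delta|\xi|$. The resonant indices make up a proportion at most $\epsilon(\delta)+2/q$, where $\epsilon(\delta)\to0$ as $\delta\to0$. Use the Cauchy--Schwarz inequality for these indices and the equation for the others. By Plancherel's theorem,
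\[
\Big\|\sum_ky_k\Big\|_T\le C\Big(\epsilon(\delta)+\frac2q\Big)^{\frac12}+\frac C{\delta q}+\sum_k\Big(\sum_n|\hat y_k(0,n)|^2\min\Big(1,\frac1{\delta T|\xi|}\Big)\Big)^{\frac12}+o(1).
\]
The last sum tends to zero as $T\to\infty$. This is clear for the modes with $|\xi|\ge(\ell T)^{-1/2}$. On the other modes, \eqref{cons} allows us to replace $y_k(0)$ by $\rho_{A_k}(0)$, with an $L^2$ error $O((\ell/T)^{1/2})$, and $\rho_{A_k}(0)$ is a fixed function of mean zero. Letting $q\to\infty$ and then $\delta\to0$ gives $\rho_A\simeq0$. The same holds for each $A_k$, so the bound on $\sum\|r_k\|_T$ gives $j_A\simeq0$.
\end{proof}

From now on, $J$ is a compact interval on which $L>0$ and whose interior meets $\Sigma$. Under the hypothesis of Theorem~B, such an interval exists by (F3).

For $A_1,A_2\in\{1,Q,Q^2\}$, define measures on $\R^2$ by
\[
\iint f_1(E)f_2(\tilde E)\,d\Theta^T_{A_1,A_2}=\frac1T\int_0^T\E\big[\rho_{A_1f_1(H)}\,\rho_{A_2f_2(H)}\big]dt.
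\]
On compact sets, the marginals of their total variations are at most $C\,dN$. Let $\Theta_{A_1,A_2}$ be their vague limits along some sequence $T\to\infty$.

\begin{lemma}\label{two}
$(1)$ $\Theta_{Q,Q}$ is supported on the diagonal, and $\Theta_{Q^2,1}=\varkappa(E)\Theta_{1,1}$.

$(2)$ Over $J$, the diagonal part of $\Theta_{1,1}$ is at least $\iota(E)N'(E)\,dE$, where $\iota>0$ Lebesgue-a.e.
\end{lemma}

\begin{proof}
$(1)$ By \eqref{Q}, Lemma~\ref{aver} applies to $Qf_1(H)$. Then Lemma~\ref{divcurl} and \eqref{jac} give $(E-\tilde E)\Theta_{Q,Q}=0$. Similarly, $A=(Q^2-\varkappa(H))f_1(H)$ obeys $\rho_{(H-z)A}\,g(z)\simeq0$ for all $z\notin\R$. Since $f_1$ is arbitrary and a measure is determined by its Borel transform, the second claim follows.

$(2)$ Let $z=E+i\eta$. Lemma~\ref{divcurl} and \eqref{jac}, applied to $g(z)$ and $g(\bar z)$, give
\[
12\eta|g(z)|^2\simeq\Im(\overline{w'}m')=\Im(\overline{w'}F),\qquad F:=m'-\frac ML\,w'.
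\]
For a.e.\ $E\in J$, the boundary values obey $\Im w'=-\pi N'$ and $\Im m'=\pi\beta N'$. By \eqref{eos}, $F(E+i0)$ is real. So the nonnegative function $\Im(\overline{w'}F)$ tends to $\pi N'|F(E+i0)|$. For $\chi\in C_c(\R)$, the kernel
\[
\int\frac{\eta\,\chi(E)\,dE}{(E_1-z)(E_2-\bar z)}
\]
is bounded by $C(1+|E_1|)^{-1}(1+|E_2|)^{-1}$ and tends to $\pi\chi(E_1)1_{E_1=E_2}$. Fatou's lemma gives the claimed bound with $\iota=|F(E+i0)|/12$.

To see that $\iota>0$, we use the similarity principle \cite{Ve}. On $J\times(0,1)$ we have $F\not\equiv0$ and $\partial_{\bar z}F=-w'\overline F/(2L)$. Let $s$ be the Cauchy transform of $\partial_{\bar z}F/F$ over this rectangle, so that $Fe^{-s}$ is analytic. Since $\int_J|w'|\,dE\le C\log(2/\eta)$, we have
\[
\int_J|s(E+i\eta)|\,dE\le C\int_0^1\log\frac2{\eta_1}\,\log\frac2{|\eta-\eta_1|}\,d\eta_1\le C.
\]
The weak $L^1$ bound for Borel transforms gives $\int_J\log_+|F|\,dE\le C$. Hence $\int_J\log_+|Fe^{-s}|\,dE\le C$, uniformly in $\eta$. Apply the sub-mean value inequality to $\log|Fe^{-s}|$ in rectangles with base at height $\eta$, whose vertical sides are chosen by Fubini's theorem. It shows that $\int\log_-|F|\,dE$ stays bounded as $\eta\to0$ on compact subintervals of the interior of $J$. By Fatou's lemma, $F(E+i0)\ne0$ a.e.
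\end{proof}

The remaining lemmas of this section concern time zero only.

\begin{lemma}\label{decay}
There is $b\in(0,1)$ such that $|G(z;x,y)|\le C\eta^{-C}\exp(-c|x-y|^b)$ for all $\theta$, whenever $\Re z\in J$ and $0<\eta=|\Im z|\le1$.
\end{lemma}

\begin{proof}
Let $\Psi_\pm=(\psi_\pm,\partial\psi_\pm)$ and $\lambda(x)=\log|\Psi_-(x)|$. The bound $\|G\|\le1/\eta$ gives $|\Psi_-(x)||\Psi_+(y)|\le C/\eta$ for $x\le y$. The Wronskian gives $|\Psi_-(x)||\Psi_+(x)|\ge1$. Hence the transfer matrix from $x$ to $y\ge x$ obeys
\begin{equation}\label{mono}
\lambda(y)-\lambda(x)\ge\log\|\mathcal T(y,x)\|-C\log(2/\eta)\ge-C\log(2/\eta).
\end{equation}

Let $P(\theta)$ be the squared Hilbert--Schmidt norm of $\mathcal T(k,0)$, with $k$ large. It extends analytically to a fixed strip, with bound $e^{Ck}$. So it is within $1$ of a polynomial of degree $k^C$ on $[0,2\pi]^\nu$. Since $L(z)\ge L(\Re z)\ge c$, this polynomial exceeds $e^{ck}$ on a set of measure at least $c$. By (F4), the boundary of that set meets at most $k^C\ve^{1-\nu}$ cubes of an $\ve$-grid. So the set contains a cube of side $k^{-C}$, which every orbit segment of length $k^{C_1}$ visits. With \eqref{mono}, we get $\lambda(y)-\lambda(x)\ge ck-C\log(2/\eta)$ for $y-x\ge2k^{C_1}$. Finally, $|G(x,y)|\le C\eta^{-1}e^{\lambda(x)-\lambda(y)}$.
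\end{proof}

Let $H^D$ be $H(0)$ with Dirichlet conditions at the points of $R\Z$. In each box its eigenvalues $E_1<E_2<\cdots$ are simple and analytic in $\theta$. Fix $q\le CR$ such that only the first $q$ can lie in $J$. Let $\vp_k$ be the real normalized eigenfunctions, and let $Q^D=\sum\dot E_k\,\vp_k\otimes\vp_k$, summed over all boxes. Let $\zeta$ be the indicator of $\{\dist(x,R\Z)\ge\sqrt R\}$. Since $\sum_{E_k\in J}\vp_k(x)^2\le C$, in each box we have
\begin{equation}\label{edge}
\sum_{E_k\in J}\|(1-\zeta)\vp_k\|^2\le C\sqrt R.
\end{equation}
Lemma~\ref{decay} and Green's formula give
\begin{equation}\label{GD}
\|\zeta(G(z)-G^D(z))\|\le C\eta^{-C}\exp(-cR^{b/2}).
\end{equation}
Let $f$ be real, smooth and supported in the interior of $J$. Put $f_r(E)=e^{irE}f(E)$, where $|r|\le s$ and $s\ge1$. The Helffer--Sj\"ostrand formula then gives
\begin{equation}\label{speed}
|f_r(H)(x,y)|\le Cs^Ce^{-c|x-y|^b},\qquad \|\zeta(f_r(H)-f_r(H^D))\|\le Cs^Ce^{-cR^{b/2}}.
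\end{equation}
The same holds with $\sqrt R/2$ in place of $\sqrt R$ in the definition of $\zeta$.

\begin{lemma}\label{box}
$(1)$ If $E_k$ and $\tilde E_l$ are the eigenvalues of any two boxes, possibly equal, then for all $\delta>0$,
\[
\E\sum_{k,l\le q}\big(\dot E_k-\dot{\tilde E}_l\big)^2\,1_{|E_k-\tilde E_l|\le\delta}\le CR^2\delta.
\]

$(2)$ For $f$ as above, $\|\zeta(f(H)^2Q-f(H^D)^2Q^D)\|_2\le C\exp(-R^{b/5})$.
\end{lemma}

\begin{proof}
Put $\sigma_k=E_1+\dots+E_k$ for $k\le q$. Second order perturbation theory gives
\[
\ddot\sigma_k=\sum_{j\le k}\av{\vp_j,\ddot u\vp_j}-2\sum_{j\le k<l}\frac{\av{\vp_j,\dot u\vp_l}^2}{E_l-E_j}.
\]
Since $\E\ddot\sigma_k=0$, it follows that
\begin{equation}\label{semi}
\ddot\sigma_k\le CR,\qquad \E|\ddot\sigma_k|\le CR,\qquad \E\sum_{l>k}\frac{\av{\vp_k,\dot u\vp_l}^2}{E_l-E_k}\le CR.
\end{equation}

$(1)$ Let $\psi(y)=(y^2+\delta^2)^{1/2}$. The second $\theta_i$-derivative of $\sum_{k,l\le q}\psi(E_k-\tilde E_l)$ has mean zero and equals
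\[
\sum_{k,l}\psi''(E_k-\tilde E_l)\big(\dot E_k-\dot{\tilde E}_l\big)^2+\sum_kc_k\ddot E_k+\sum_l\tilde c_l\ddot{\tilde E}_l.
\]
Here $c_k=\sum_l\psi'(E_k-\tilde E_l)$ increases with $k$, and $|c_k|\le q$. Summation by parts and \eqref{semi} give $\sum c_k\ddot E_k\ge-q|\ddot\sigma_q|-CR^2$. The same holds for the last sum. It remains to note that $\psi''\ge c/\delta$ on $[-\delta,\delta]$.

$(2)$ Put $A=f(H)\dot uf(H)$, and define $A^D$ and $\Pi^D_s$ using $H^D$. By \eqref{semi}, $\|\Pi_s^DA^D-f(H^D)^2Q^D\|_2^2\le CR/s$. By \eqref{speed}, we may replace $H$ by $H^D$ in both factors of $\zeta f_r(H)\dot uf_{-r}(H)$. Therefore
\begin{equation}\label{cmp}
\|\zeta(\Pi_sA-f(H^D)^2Q^D)\|_2\le C(R/s)^{1/2},\qquad R\le s\le\exp(R^{b/4}).
\end{equation}
Removing $\zeta$ costs $CR^{-1/4}$, as in \eqref{edge}. The choice $R=\sqrt s$ thus gives $\|\Pi_sA-\Pi_{2s}A\|_2\le Cs^{-1/8}$. By \eqref{Q}, $\|\Pi_sA-f(H)^2Q\|_2\le Cs^{-1/8}$. Now use \eqref{cmp} again, with $s=\exp(R^{b/4})$.
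\end{proof}

\begin{lemma}\label{nonzero}
In the interior of $J$, the measure $\varkappa\,dN$ is absolutely continuous. For at least one choice of the coordinate $\theta_i$ it is not zero there.
\end{lemma}

\begin{proof}
Let $y$ solve $Hy=Ey$ with $y(0)=0$ and $y_x(0)=1$, and put $Y(E,\theta)=y(R)$. This function is analytic and bounded by $e^{CR}$ on a fixed complex neighborhood of $J\times\T^\nu$. At its real zeros, $|\partial_EY|=\int_0^Ry^2dx/|y_x(R)|\ge e^{-CR}$.

Fix $E$ and all coordinates but $\theta_i$. If $E=E_k(\theta)$ and $|\dot E_k|\ge1/R$ for some $\theta_i$, then $|\dot Y|\ge e^{-CR}$ there. By Jensen's formula, $Y$ then has at most $CR$ zeros in $\theta_i$. Lemma~\ref{box}(2) and the area formula give
\[
\int f^4\varkappa\,dN=\lim_{R\to\infty}\frac1R\,\E\sum_{k\le q}f(E_k)^4\dot E_k^2\le C\int f^4dE,
\]
with $C$ independent of $f$. This proves the first claim.

Suppose that $\varkappa\,dN$ vanishes in the interior of $J$ for every coordinate. Choose a compact interval $J_1$ in the interior with positive $dN$-measure, and take $f=1$ on $J_1$. By Lemma~\ref{box}(2),
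\[
\E\sum_{E_k\in J_1}|\nabla E_k|^2\|\zeta\vp_k\|^2\le CR\exp(-2R^{b/5}).
\]
On average, at least $cR$ eigenvalues of a box lie in $J_1$. Put $\sigma=\exp(-\frac12R^{b/5})$. By \eqref{edge}, there are an index $k$ and a set $X\subset\T^\nu$ of measure at least $c$ on which $E_k\in J_1$, $\|\zeta\vp_k\|\ge\frac12$ and $|\nabla E_k|\le\sigma$.

Approximate $Y$ within $e^{-R^2}$ in $C^2(J\times[0,2\pi]^\nu)$ by a polynomial $P$ of degree $R^C$. For $\theta\in X$, the point $(E_k(\theta),\theta)$ lies within $e^{-R^2/2}$ of the set
\[
\{P=0,\ |\nabla_\theta P|^2<4\sigma^2|\partial_EP|^2\}.
\]
Along any curve in this set, $|dE|\le2\sigma|d\theta|$. By (F4), $E_k(X)$ is covered by $R^C$ intervals of length $C\sigma$. Hence, for some $E_*\in J_1$, we have $\sigma\,\tau(\zeta\Im G^D(E_*+i\sigma)\zeta)\ge R^{-C}$. The operator $G-G^D$ has bounded rank per box, so \eqref{GD} allows us to replace $G^D$ by $G$. Thus
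\[
R^{-C}\le\int\frac{\sigma^2\,dN(E)}{(E-E_*)^2+\sigma^2}\le2\big(L(E_*+i\sigma)-L(E_*)\big).
\]
By (F3) and the Poisson formula, the right-hand side is at most $C\exp(-R^c)$. This is a contradiction for large $R$.
\end{proof}

\section{Proof of the Main Results}\label{s3}

\begin{proof}[Proof of Theorem A]
Parts (1) and (2) are Lemma~\ref{global}. The components of the sum in part (3) are the functions $p=4S(t;x,x)$ for $i=1,\dots,\nu$. They are bounded by \eqref{Sbd}.
\end{proof}

For Theorem~B, fix a coordinate as in Lemma~\ref{nonzero}. By Egorov's theorem, there is a compact set $\cE$ in the interior of $J$ with $\int_\cE\varkappa N'dE>0$, on which the difference quotients of $N$ converge uniformly to $N'$ and $c\le N'\le C$.

The next lemma rules out concealment by tunneling. It says that solitons with nearly equal energies and different values of $Q$ spend a negligible time together.

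\begin{lemma}\label{bind}
The measure $\Gamma=\Theta_{Q^2,1}+\Theta_{1,Q^2}-2\Theta_{Q,Q}$ gives zero mass to $\{(E,E):E\in\cE\}$.
\end{lemma}

\begin{proof}
Put $\delta_1=T^{-\ve}$ and $R=\delta_1T$. We take $\ve>0$ so small that $\delta_1^{-2}\le R$ and that, for $\delta=\delta_1$ and $t\le T$, the bound in Lemma~\ref{equi} is at most $C\delta_1R$.

\emph{Step 1: Approximate eigenfunctions.} Let $J_1$ be a compact interval in the interior of $J$ whose interior contains $\cE$. Choose $f$ as in \eqref{speed}, with $0\le f\le1$ and $f=1$ on $J_1$. The indices $k,l$ now run over the eigenvalues in $J_1$ of all boxes, and $x_k$ is the center of the box of $k$. We write $\sum_k'$ for $R^{-1}\E$ of the sum over the box $[0,R]$. With $s=T^{10}$, put
\[
\Omega=f(H)\,\frac1{2s}\int_{-s}^se^{irH}e^{-irH^D}dr,\qquad \phi_k=\Omega\vp_k,\qquad \phi_k(t)=W\phi_k.
\]
The operator $\Omega$ is a real contraction with range in the spectral subspace of $J$. Hence $\sum_l\phi_l(t,x)^2\le C$. The definition and \eqref{speed} give
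\[
\|(H-E_k)\phi_k\|\le T^{-10},\qquad \|(x-x_k)\phi_k\|\le CR,\qquad \|\zeta(\phi_k-\vp_k)\|\le C/T.
\]
Since $\|\phi_k\|\le1$, \eqref{edge} implies $\sum_k'\|\phi_k-\vp_k\|^2\to0$. Together with Lemma~\ref{box}(2), this shows that
\[
\Big\|\sum_k\chi(E_k)\dot E_k^{\,r}\,\phi_k\otimes\phi_k-\chi(H)Q^r\Big\|_2\to0,\qquad r=0,1,2,
\]
for smooth $\chi$ supported in $J_1$. By \eqref{l2}, with $\E$ now including an average over a box, the corresponding densities are close uniformly in $t$. Thus, for continuous $F$ supported in $J_1\times J_1$,
\begin{equation}\label{Gamma}
\int F\,d\Gamma=\lim{\sum_k}'\sum_lF(E_k,E_l)(\dot E_k-\dot E_l)^2O_{kl},\qquad O_{kl}=\frac1T\int_0^T\!\!\int\phi_k^2\phi_l^2\,dx\,dt.
\end{equation}
Note that $\sum_lO_{kl}\le C$. Also, if $X^+$ is the $\delta_1$-neighborhood of a set $X$, then $\sum_k'1_X(E_k)\le\int_{X^+}dN+o(1)$, uniformly in $X$. By symmetry, the terms of \eqref{Gamma} with $E_k\in X$ or $E_l\in X$ contribute at most $C\int_{X^+}dN+o(1)$.

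\emph{Step 2: Displacement.} At time $T$, put
\[
\cD=W^*xW-x=\int_0^TW(0,t)(6u-12H)W(t,0)\,dt.
\]
Then $\|\cD\Lambda^{-1}\|\le CT$ and $[H,\cD]=2\partial-2W^*\partial W$. Fix a smooth function $0\le\chi\le1$, supported in $[0,5]$ and equal to $1$ on $[1,4]$. For $\dist(E,\cE)\le6\delta_1$, the function $\chi_E=\chi((\cdot-E)/\delta_1)$ has mass $N_E=\int\chi_E\,dN\ge c\delta_1$. For these $E$, put
\[
d(E)=\frac1{N_E}\int_0^T\E j_{\chi_E}\,dt=O(T).
\]
Let $d^*(E)$ be the supremum of $d$ over the part of its domain in $[E,\infty)$, or $-CT$ if that part is empty. This function is nonincreasing and $O(T)$.

Let $\dist(E_k,\cE)\le\delta_1$, and let $P$ be the spectral projection on $|H-E_k|\le\delta_1^2$. We apply \eqref{heis} to $A=\chi_E(H)$ and
\[
h=N_Ex-\int_0^t\E j_{\chi_E}+\partial^{-1}\rho_{\chi_E}.
\]
We may replace $H$ by $H-E_k$ in both terms of \eqref{heis}. The first term is then nonnegative if $E\ge E_k$, and nonpositive if $E=E_k-5\delta_1$. The second term is $O(\delta_1^2)$ between two factors $P$. Integrate in time, use Lemma~\ref{equi}, and divide by $N_E$. On the range of $P$ we obtain
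\begin{equation}\label{order}
d^*(E_k)-CR\le P\cD P\le d^*(E_k-5\delta_1)+CR.
\end{equation}

Fix a large number $C_0$; constants $C_1$ may depend on it. Call $k$ \emph{good} if $\dist(E_k,\cE)\le\delta_1$ and
\[
d^*(E_k-\delta)-d^*(E_k+\delta)\le C_0T\delta\qquad\text{for all }\delta\ge\delta_1.
\]
Let $X$ be the set of energies within $\delta_1$ of $\cE$ at which the last condition fails. By Vitali's lemma, $X^+$ is covered by intervals centered on $\cE$, of total length $C/C_0$. Hence $\int_{X^+}dN\le C/C_0$.

For good $k$ we have $\|(1-P)\phi_k\|\le T^{-9}$ and $\|(H-E_k)(\cD-d^*(E_k))\phi_k\|\le C$. So the component of $(\cD-d^*(E_k))\phi_k$ outside the range of $P$ is $O(\delta_1^{-2})$. By \eqref{order}, the other component is at most $C_1R$. Therefore
\begin{equation}\label{pos}
\|(x-x_k-d^*(E_k))\phi_k(T)\|\le C_1R.
\end{equation}

\emph{Step 3: Counting collisions.} Put $\mathcal P_{kl}(t)=\iint_{x>y}\phi_k(t,x)^2\phi_l(t,y)^2\,dx\,dy$. By \eqref{jac},
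\[
\frac{d\mathcal P_{kl}}{dt}=12\int\big(\phi_k^2\,\phi_lH\phi_l-\phi_l^2\,\phi_kH\phi_k\big)dx.
\]
Hence
\[
12T(E_l-E_k)O_{kl}=\mathcal P_{kl}(T)-\mathcal P_{kl}(0),
\]
up to errors whose total under $\sum_k'\sum_l$ is $O(T^{-9})$. Let $k,l$ be good, with $\delta/2<|E_k-E_l|\le\delta$ and $\delta\ge T^{-2}$. Then $|d^*(E_k)-d^*(E_l)|\le C_0\lambda$, where $\lambda=T\delta+R$. By \eqref{pos} and Chebyshev's inequality,
\[
|\mathcal P_{kl}(T)-\mathcal P_{kl}(0)|\le C_1\min(1,\lambda^2|x_k-x_l|^{-2}).
\]
Apply Lemma~\ref{box}(1) and sum over the box of $l$. Apart from the negligible errors, these pairs contribute to \eqref{Gamma} at most
\[
\frac{C_1}{T\delta}\cdot\frac1R\cdot\frac\lambda R\cdot R^2\delta=C_1(\delta+\delta_1).
\]
The sum over dyadic $\delta\in[T^{-2},\delta_0]$ is at most $C_1(\delta_0+\delta_1\log T)$.

For the pairs with $|E_k-E_l|\le T^{-2}$, we use only that $\|(x-x_k)\phi_k(t)\|\le CT$ for $t\le T$. It gives $O_{kl}\le C\min(1,T^2|x_k-x_l|^{-2})$. By Lemma~\ref{box}(1), these pairs contribute at most $C/T$.

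Now take $0\le F\le1$ equal to $1$ on $\{(E,E):E\in\cE\}$ and supported in the $\delta_0/2$-neighborhood of this set. Steps 1--3 give
\[
\int F\,d\Gamma\le C_1\delta_0+\frac C{C_0}+C\int_{0<\dist(E,\cE)\le\delta_0}dN.
\]
By \eqref{Gamma}, $\Gamma\ge0$ near $\cE\times\cE$. Let $\delta_0\to0$ and then $C_0\to\infty$.
\end{proof}

\begin{lemma}\label{lower}
For all large $T$, we have $\big|\int_0^T\E[vp]\,dt\big|\ge cT^2$.
\end{lemma}

\begin{proof}
Suppose that $\frac1T\int_0^T\E\rho_Q^2\,dt\to0$ along a sequence. Define the measures $\Theta$ along a subsequence, and use the admissible scale $T/\log T$. Since $Q$ is regular,
\[
\iint f(E)\,d\Theta_{Q,Q}=\lim\frac1T\int_0^T\E[\rho_{Qf(H)}\rho_Q]\,dt=0,\qquad f\in C_c(\R).
\]
By Lemma~\ref{two}(1), $\Theta_{Q,Q}=0$. By both parts of that lemma, the mass of $\Gamma$ on the diagonal over $\cE$ is then at least $2\int_\cE\iota\varkappa N'dE>0$. This contradicts Lemma~\ref{bind}.

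In view of Lemma~\ref{vQ}, we conclude that $\int_0^T\E v^2dt\ge cT$ for large $T$. The first identity in \eqref{energy} gives $\|S(T)\|_2\|V\|_2\ge cT$. The second identity now gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem B]
The function $v$ is bounded and $\E p^2\le\mathcal M(t)^2$. So part (1) follows from Lemma~\ref{lower}.

Split $U=U_{\le n_0}+U_{>n_0}$ according to the size of $|n|$. Suppose that part (2) fails for every $c_0>0$. Then
\begin{equation}\label{tight}
\lim_{n_0\to\infty}\limsup_{T\to\infty}\|U_{>n_0}\|_T=0.
\end{equation}
We claim that every scale $\ell$ is admissible. The map $U\mapsto\rho_f$ commutes with translations of $\T^\nu$. By the resolvent identity and the Helffer--Sj\"ostrand formula, it is Lipschitz in $L^2(\T^\nu)$ on uniformly bounded sets. Therefore
\[
\|\rho_f(t,\cdot+h)-\rho_f(t)\|_{L^2}\le Cn_0|h|+C\|U_{>n_0}(t)\|_{L^2},
\]
and \eqref{tight} holds for $\rho_f$ as well. Each fixed nonzero Fourier mode is removed by averaging at a scale that tends to infinity. This proves the claim.

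By Lemmas~\ref{vQ} and~\ref{aver}, $v\simeq0$ for every scale $\ell$. A diagonal argument gives
\[
\lim_{r\to\infty}\limsup_{T\to\infty}\|\av v_r\|_T=0.
\]
Let $\bar v$ be the average of $v(t,\cdot)$ over $[x,x+r^2]$. By \eqref{cons}, $v-\av v_r$ is the $x$-derivative of a function of size $O(r)$. Hence $\|\bar v\|_T\le\|\av v_r\|_T+C/r$. Moreover,
\[
v=\bar v+e_x,\qquad e(t,x)=-\int_0^{r^2}\Big(1-\frac y{r^2}\Big)v(t,x+y)\,dy.
\]
We have $|e|\le Cr^2$ and, by \eqref{Sbd}, $|\dot e|\le Cr^2(1+t)$. Integration by parts on the torus gives
\[
\E[vp]=\E[\bar vp]-\E[e\,\dot U_{\le n_0}]+\E[\dot e\,U_{>n_0}].
\]
Since $|p|\le C(1+t)$, it follows that
\[
\frac1{T^2}\Big|\int_0^T\E[vp]\,dt\Big|\le C\|\av v_r\|_T+\frac Cr+\frac{Cr^2n_0}T+Cr^2\|U_{>n_0}\|_T.
\]
Let $T\to\infty$, then $n_0\to\infty$, and then $r\to\infty$. The right-hand side tends to zero, which contradicts Lemma~\ref{lower}. This proves part (2).

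An orbit that is precompact in $L^2(\T^\nu)$ would satisfy \eqref{tight}. Boundedness in some $H^s$ with $s>0$ implies precompactness. So does almost periodicity in the mean-square norm, since that norm of $u(t_1,\cdot)-u(t_2,\cdot)$ equals $\|U(t_1)-U(t_2)\|_{L^2}$. This gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $U_0=\lambda(\cos\theta_1+\cos\theta_2)$ with $|\lambda|$ large, $L$ is positive at the bottom of the spectrum by Bjerkl\"ov's theorem \cite{Bj}; see also \cite{FSW,SS}. We may regard $U_0$ as a function on $\T^\nu$ for any $\nu\ge2$. By (F3) and the continuity of $\min\Sigma$, the condition $L(\min\Sigma)>0$ persists under small analytic perturbations. Now apply Theorem~B.
\end{proof}

\end{document}
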